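\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Pic}{Pic}
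\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem*{cor*}{Corollary}

\begin{document}

\title{Manin's conjecture for cubic hypersurfaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D45 (11E76, 11P55, 14G05)}

\begin{abstract}
Let $X\subset\PP^{n-1}$ be an irreducible cubic hypersurface over $\Q$ that is not a cone. For $n\geq 1419$ we prove an asymptotic formula for the number of rational points of height at most $B$ on a Zariski open subset of $X$. Nothing is assumed about the singularities of $X$ or the linear spaces that it contains. The main term has the order $B^{n-3}(\log B)^{b-1}$ predicted by Manin's conjecture, where $b\in\{1,2,3\}$ is determined by the hyperplane sections of $X$.
\end{abstract}

\maketitle

\section{Introduction}

Let $C\in\Z[v_1,\ldots,v_n]$ be a cubic form and let $X\subset\PP^{n-1}$ be the hypersurface $C=0$. Write $|\bv|=\max_i|v_i|$, and for a Zariski open subset $U\subseteq X$ put
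$$
N(U;B)=\tfrac12\#\big\{\bv\in\Z^n \text{ primitive}:~[\bv]\in U,~|\bv|\leq B\big\}.
$$
Manin's conjecture \cite{FMT,BM}, as developed for singular varieties in \cite{BT}, predicts that for suitable $U$ this is asymptotic to a constant multiple of $B^a(\log B)^{b-1}$. The exponents are read off from a resolution of $X$. We are interested in what can be proved when nothing is known about $C$, except that it genuinely involves many variables.

Two invariants will be important. The order $\ord(C)$ is the least number of variables in which $C$ can be written after a linear substitution, so that $X$ is a cone precisely when $\ord(C)<n$. The $h$-invariant $h=h(C)$ is the least codimension of a subspace of $\Q^n$ on which $C$ vanishes. Equivalently, it is the least $h$ for which $C=L_1Q_1+\cdots+L_hQ_h$ with rational linear forms $L_i$ and quadratic forms $Q_i$.

The circle method is effective when $h$ is large. For $h\geq17$ it follows from work of Davenport and Lewis \cite{DL} that
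\begin{equation}\label{DL}
\#\{\bv\in\Z^n:~C(\bv)=0,~|\bv|\leq B\}=\big(\sigma_\infty\textstyle\prod_p\sigma_p+o(1)\big)B^{n-3},
\end{equation}
where $\sigma_\infty$ and $\sigma_p$ are the local densities defined below, and the product is absolutely convergent. For arbitrary boxes this is the case $r=1$ of Schmidt \cite[Theorem 2]{S82}, or of Dietmann \cite[Theorem 3]{D}. Work of Heath-Brown \cite{HB} and Bernert leads to an asymptotic formula for $h\geq 14$, as recorded in \cite[\S1]{KR}. Bonolis, Browning, Glas and Wang \cite{BBGW} have recently shown that $X(\Q)\neq\emptyset$ whenever $n\geq10$, and they ask for the weakest conditions under which an asymptotic formula can be proved.

When $h$ is small these methods do not help with the counting problem, however large $n$ may be. Nor does Birch's theorem \cite{Birch} once $h\leq8$, since $X$ is singular wherever all of the $L_i$ and $Q_i$ vanish. Asymptotic formulae are known for special equations, such as $z^3=yQ(\x)$ for certain definite quadratic forms $Q$ \cite{LWZ,LWW}, and the Perazzo-type fourfold in \cite{BMW}. The best general result is a lower bound of Kumaraswamy and Rome \cite{KR}. They prove that
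\begin{equation}\label{KR}
N(X;B)\gg B^{n-9}
\end{equation}
if $n\geq39$ and $X$ is not a cone, which confirms a conjecture of Wooley for these hypersurfaces. They improve the exponent to $n-7-\varepsilon$ for $n\gg\varepsilon^{-1}$, outside one family of forms, and to $n-3-\varepsilon$ for certain forms that are linear in five of the variables.

We will obtain an asymptotic formula for every irreducible cubic form of large order. Suppose that $C$ is irreducible over $\Q$, so that $h\geq2$. Let $b$ be the largest number of irreducible factors over $\Q$, counted with multiplicity, of the restriction of $C$ to a rational hyperplane. Thus
$$
b=\begin{cases}
1,&\text{if $h\geq3$,}\\
3,&\text{if $C=LQ+L_1L_2L_3$ for rational forms $L,L_i,Q$,}\\
2,&\text{otherwise.}
\end{cases}
$$
Put $\gamma=1$ if $b\leq2$. If $b=3$, fix a representation as above and put $\gamma=\frac12,\frac14$ or $\frac1{12}$, according as $L_1L_2L_3$ has three, two or one distinct factors on the hyperplane $L=0$. Finally, define
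\begin{align*}
\sigma_p&=\lim_{f\to\infty}p^{-f(n-1)}\#\{\bv\bmod p^f:~C(\bv)\equiv0\bmod p^f\},\\
\sigma_\infty&=\lim_{\eta\to0}(2\eta)^{-1}\vol\{\bv\in[-1,1]^n:~|C(\bv)|\leq\eta\},\\
\fS&=\lim_{P\to\infty}\prod_{p\leq P}\Big(1-\frac1p\Big)^{b-1}\sigma_p.
\end{align*}

\begin{theorem}\label{main}
Let $C$ be irreducible over $\Q$, with $\ord(C)\geq1419$. Then $\sigma_\infty$ and $\fS$ exist and are positive, and there is a non-empty Zariski open subset $U\subseteq X$ such that
$$
N(U;B)\sim\frac{\gamma\,\sigma_\infty\,\fS}{2\zeta(n-3)}\,B^{n-3}(\log B)^{b-1}
$$
as $B\to\infty$. The exponents of $B$ and $\log B$ are those predicted by Manin's conjecture.
\end{theorem}

The set $U$ is obtained by deleting at most five linear sections. Something must be deleted in general, since $X$ contains a linear space with $\gg B^{n-h}$ points of height at most $B$. A hypothesis on the order is also needed: a cone over an anisotropic form in nine variables has only $O(B^{n-9})$ such points.

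A reducible cubic hypersurface contains a rational hyperplane. We can therefore replace the exponent in \eqref{KR} by the expected one when $n$ is large.

\begin{cor*}
Let $X\subset\PP^{n-1}$ be a cubic hypersurface over $\Q$ that is not a cone, with $n\geq1419$. Then $N(X;B)\gg B^{n-3}$ as $B\to\infty$.
\end{cor*}

Theorem \ref{main} will be deduced from \eqref{DL} and the following result, which requires fewer variables as $h$ decreases.

\begin{theorem}\label{main'}
The conclusions of Theorem \ref{main} hold for every irreducible cubic form with
$$
\ord(C)>2h^2+54h+42.
$$
\end{theorem}

Projection from a linear space on $X$ fibres it into affine quadrics. This fibration goes back to Watson \cite{W}, and it underlies \cite{SJ} and \cite{KR}. Browning and Heath-Brown \cite{BHB} have proved Manin's conjecture for a particular quadric bundle by counting on the fibres, uniformly in their coefficients. In our setting the main contribution comes from fibres whose quadratic coefficients are as large as $B$. We must control all of these, including the ones that are nearly degenerate over $\R$ or modulo a large integer.

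To do so we use a regularisation procedure, in the spirit of Schmidt \cite{S85}, to arrange that the relevant degeneration happens only along linear spaces. We then replace the equation on each fibre by a congruence and an inequality. A similar localisation is used in \cite{BLS}, but here the modulus must vary with the fibre, and it can be as large as $B$. The powers of $\log B$ arise from summing over these moduli.

We have not tried to optimise the number $1419$, and we obtain no explicit error term. The leading constant has the shape predicted in \cite{BT}, but we have not checked the rational factor $\gamma$ against the recipe given there.

Throughout, $e(\alpha)=e^{2\pi i\alpha}$, and $\|\alpha\|$ is the distance from $\alpha$ to the nearest integer. Subspaces and linear forms are defined over $\Q$. Implied constants may depend on $C$ and on the weight function $w$ introduced below.

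\section{Preliminaries}\label{prelim}

This section reduces the theorems to five propositions and sets up the analytic argument. Unless stated otherwise, $C$ satisfies the hypotheses of Theorem \ref{main'}.

Let $T$ be the symmetric trilinear form with $T(\bv,\bv,\bv)=6C(\bv)$. It has integer coefficients, and
\begin{equation}\label{taylor}
C(\ba+\x)=C(\ba)+\tfrac12T(\ba,\ba,\x)+\tfrac12T(\ba,\x,\x)+C(\x).
\end{equation}
The order of $C$ is the codimension of the space of $\bu$ with $T(\bu,\cdot,\cdot)=0$. We call a subspace $V$ \emph{isotropic} if $C$ vanishes on it, in which case $T$ vanishes on $V^3$.

A \emph{$k$-chain} in an isotropic subspace $V$ consists of vectors $\bu_i,\bu_i'\in V\cap\Z^n$, for $1\leq i\leq5k$, with the following two properties. First,
\begin{equation}\label{tri}
T(\bu_i,\bu_j',\cdot)=0\quad\text{for $i>j$.}
\end{equation}
Secondly, if $\ell_i$ is the linear form $T(\bu_i,\bu_i',\cdot)$, then each of the five $k$-tuples
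$$
\bA_t=(\ell_{(t-1)k+1},\ldots,\ell_{tk}),\qquad 1\leq t\leq5,
$$
is linearly independent. The forms $\ell_i$ vanish on $V$. It follows from \eqref{tri} that $\bu_1,\ldots,\bu_{5k}$ are linearly independent.

\begin{pro}\label{normal}
At least one of the following holds.
\begin{enumerate}
\item[(I)] We have $b=1$, and some isotropic subspace $V$ contains a $3$-chain.
\item[(II)] There are unimodular coordinates $\bv=(\x,\y,\z)\in\Z^m\times\Z^k\times\Z^s$, with $k\in\{1,2\}$ and $s\geq0$, in which
$$
C(\bv)=\sum_{i=1}^k y_iQ_i(\bv)+c(\z),
$$
and the subspace $V=\{\y=\0,~\z=\0\}$ contains a $k$-chain. If $k=1$, then $c$ is non-zero and has exactly $b$ irreducible factors, these being the restrictions of $L_1,L_2,L_3$ when $b=3$. If $k=2$, then either $c\neq0$ and $b=1$, or $c=0$ and $b=2$.
\end{enumerate}
\end{pro}

In case (I) let $U$ be the complement in $X$ of the five linear spaces $\bA_t=\0$. In case (II) let $U$ be the complement of $\y=\0$. By a weight we mean a smooth, compactly supported function $w:\R^n\to\R_{\geq0}$. We put
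$$
N_w(B)=\sum_{\substack{\bv\in\Z^n\setminus\{\0\}\\ [\bv]\in U}}w(\bv/B),\qquad
\sigma_\infty(w)=\lim_{\eta\to0}\frac1{2\eta}\int_{|C(\bv)|\leq\eta}w(\bv)\dd\bv,
$$
and we abbreviate $\cL=(\log B)^{b-1}$.

\begin{pro}\label{caseI}
In case {\rm(I)} we have $N_w(B)=(\sigma_\infty(w)\fS+o(1))B^{n-3}$.
\end{pro}

\begin{pro}\label{caseII}
In case {\rm(II)} we have $N_w(B)=(\gamma\sigma_\infty(w)\fS+o(1))B^{n-3}\cL$.
\end{pro}

\begin{pro}\label{local}
The limits $\sigma_p$, $\fS$ and $\sigma_\infty(w)$ exist, and $\fS>0$. Moreover $\sigma_\infty(w)>0$ if $w(\0)>0$.
\end{pro}

The last proposition identifies the exponents.

\begin{pro}\label{geom}
Let $C$ be any irreducible cubic form with $\ord(C)\geq4$ for which the limits $\sigma_p$ and $\fS$ exist and are positive. Then $X$ has canonical singularities, and Manin's conjecture predicts the order of growth $B^{n-3}(\log B)^{b-1}$.
\end{pro}

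Let us deduce the theorems. Given $\lambda>1$, choose a weight $w$ lying between the characteristic functions of $[-1,1]^n$ and $[-\lambda,\lambda]^n$. The first of these functions then lies between $w(\lambda\bv)$ and $w(\bv)$, and the real densities of these two weights are in the ratio $\lambda^{3-n}$. On letting $\lambda\to1$ we see that $\sigma_\infty$ exists and is positive, and that Propositions \ref{caseI} and \ref{caseII} hold with the box $[-1,1]^n$ in place of $w$. M\"obius inversion and Proposition \ref{geom} now give Theorem \ref{main'}.

Theorem \ref{main} follows for $h\leq16$, since then $2h^2+54h+42\leq1418$. For $h\geq17$ we use \eqref{DL} with $U=X$. In this case the densities are positive because $C$ has a non-singular rational zero. Indeed, we may suppose that $\ord(C)=n$, and then $C$ has a non-trivial zero by \cite{HB}. If this zero is singular, we can write $C=v_1q(v_2,\ldots,v_n)+C(0,v_2,\ldots,v_n)$ with $q\neq0$, and solve for $v_1$.

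We now describe how the equation will be detected. Let $m=\dim V$ and $\Lambda=V\cap\Z^n$. By \eqref{taylor}, $C$ has degree at most two on each coset $\ba+\Lambda$. Put
$$
S(\alpha;\ba)=\sum_{\bv\in\ba+\Lambda}w(\bv/B)e(\alpha C(\bv)).
$$
Fix an even Schwartz function $K$ whose Fourier transform $\widehat K$ takes values in $[0,1]$, equals $1$ on $[-1,1]$, and vanishes outside $(-2,2)$. Let $M$ be a positive integer and let $\Delta\geq4M$. The function $\kappa(\alpha)=\sum_{j\in\Z}\widehat K(\Delta(\alpha-j/M))$ takes values in $[0,1]$. On $[0,1]$ it equals $1$ outside the set
$$
\fm=\{\alpha\in[0,1]:~|\alpha-j/M|>1/\Delta\text{ for all }j\in\Z\}.
$$
For $l\in\Z$ we have
$$
\int_0^1\kappa(\alpha)e(\alpha l)\dd\alpha=\frac M\Delta\,\one_{M\mid l}\,K\Big(\frac l\Delta\Big)=\Theta_{M,\Delta}(l),
$$
say. Hence
\begin{equation}\label{kernel}
\Big|\sum_{\bv\in\ba+\Lambda}w(\bv/B)\big(\one_{C(\bv)=0}-\Theta_{M,\Delta}(C(\bv))\big)\Big|\leq\int_\fm|S(\alpha;\ba)|\dd\alpha.
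\end{equation}

We will use a large parameter $P$, an integer $E$ with $2^E\geq P^6$, and a real number $\eta$ with $0<\eta\leq P^{-2}$. Set
$$
W=\prod_{p\leq P}p^{2E},\qquad\Delta=\eta B^3,\qquad\Psi(\bv)=\eta^{-1}w(\bv)K(C(\bv)/\eta).
$$
In case (I) let $\chi(\bv)=W\one_{W\mid C(\bv)}$. In case (II) we define $\chi$ in the same way, except that $\chi(\bv)=0$ if $p^E\mid\gcd(\y)$ for some $p\leq P$. The function $\chi$ has period $W$, and $\chi(\lambda\bv)=\chi(\bv)$ for $\lambda$ coprime to $W$. Let $\overline\chi$ be its mean value.

In case (II) we also fix a smooth function $\psi:\R^k\to[0,1]$ that vanishes for $|\y|\leq1$ and equals $1$ for $|\y|\geq2$, and we put $w_\delta(\bv)=w(\bv)\psi(\y/\delta)$. The following facts will be proved together with Proposition \ref{local}.

\begin{lemma}\label{limits}
We have $\overline\chi\to\prod_{p\leq P}\sigma_p$ as $E\to\infty$. We have $\int\Psi\to\sigma_\infty(w)$ as $\eta\to0$, provided in case {\rm(II)} that $w$ vanishes near $\y=\0$. In case {\rm(II)} we have $\sigma_\infty(w_\delta)\to\sigma_\infty(w)$ as $\delta\to0$.
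\end{lemma}

We always let $B\to\infty$ first, so terms $o(1)$ may depend on $P,E$ and $\eta$. Proposition \ref{normal} is proved in \S\ref{s:normal}. The estimates that we need are collected in \S\S\ref{s:S}--\ref{s:rho}, and Propositions \ref{caseI} and \ref{caseII} are derived in \S\S\ref{s:I}--\ref{s:II}. The last two sections, which do not depend on \S\S\ref{s:I}--\ref{s:II}, treat Propositions \ref{local} and \ref{geom}.

\section{A normal form for $C$}\label{s:normal}

We try to build a chain one pair at a time. If the attempt fails, we learn something about $T$.

\begin{lemma}\label{greedy}
Let $V$ be an isotropic subspace that contains no $k$-chain. Let $\cF$ be a space of linear forms, of dimension $d\geq k-1$, that contains $T(\bu,\bu',\cdot)$ for all $\bu,\bu'\in V$. Then there is a subspace $V'\subseteq V$ of codimension at most $(5k-1)d$ in $V$, and a subspace $\cF'\subseteq\cF$ of dimension $k-1$, such that
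$$
T(\bu,\bu',\cdot)\in\cF'\quad\text{for all $\bu\in V'$ and $\bu'\in V$.}
$$
\end{lemma}

\begin{proof}
Suppose that $\bu_j,\bu_j'$ have been chosen for $j<i$, where $i\leq5k$. Let $V'$ be the space of $\bu\in V$ with $T(\bu,\bu_j',\cdot)=0$ for all $j<i$. Its codimension in $V$ is at most $(i-1)d$. Let $\cF'$ be spanned by the forms $\ell_j$ that have already been placed in the tuple to which $\ell_i$ will belong. If $T(\bu,\bu',\cdot)\notin\cF'$ for some $\bu\in V'$ and $\bu'\in V$, we take integer multiples of these vectors as $\bu_i,\bu_i'$. This must fail for some $i\leq5k$. We then enlarge $\cF'$ to have dimension $k-1$.
\end{proof}

Let $\cF$ be a $k$-dimensional space of linear forms with common kernel $\Pi$, and let $V\subseteq\Pi$ be a subspace. We call $(\cF,V)$ a \emph{$k$-pair} if $T(V,\Pi,\Pi)=0$. In this case $V$ is isotropic, and $T(\bu,\bu',\cdot)\in\cF$ for $\bu,\bu'\in V$. Moreover the restriction $c=C|_\Pi$ is invariant under translation by $V$. Hence $C$ takes the shape in (II), on choosing a basis of $\Z^n$ adapted to $V\subseteq\Pi$. For a $0$-pair, the codimension of $V$ in $\Q^n$ is at least $\ord(C)$.

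\begin{lemma}\label{descend}
Let $(\cF,V)$ be a $k$-pair with $k\geq1$, and let $r$ be the codimension of $V$ in $\Q^n$. If $V$ contains no $k$-chain, then there is a $(k-1)$-pair $(\cF',V'')$ with $\cF'\subset\cF$, in which $V''$ has codimension at most $2r+(5k-1)k-(k-1)$.
\end{lemma}

\begin{proof}
Let $V'$ and $\cF'$ be given by Lemma \ref{greedy}, and write the kernel of $\cF'$ as $\Pi'=\Pi\oplus\Q\be$. For $\bu\in V'$ and $\bu'\in V$ we have $T(\bu,\bu',\be)=0$. Thus $T(\bu,\cdot,\be)$ defines a linear form on $\Pi'/V$, which has dimension $r-(k-1)$. Let $V''$ consist of the $\bu\in V'$ for which this form is zero. Since $T(V,\Pi,\Pi)=0$, we have $T(V'',\Pi',\Pi')=0$.
\end{proof}

We can now prove Proposition \ref{normal}. If $b=3$, the form $L$ and the subspace $L=L_1=L_2=L_3=0$ give a $1$-pair with $r\leq4$. This subspace contains a $1$-chain, since otherwise Lemma \ref{descend} would give $\ord(C)\leq12$. So we are in case (II).

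Suppose that $b\leq2$, and let $V_0$ be isotropic of codimension $h$. If $V_0$ contains a $3$-chain, then $h\geq3$ and we are in case (I). Otherwise we apply Lemma \ref{greedy} with $k=3$, taking $\cF$ to be the annihilator of $V_0$. We obtain a subspace $V'$ of codimension at most $15h$ in $\Q^n$, and a two-dimensional space $\cF'$ with kernel $\Pi\supseteq V_0$, such that $T(V',V_0,\Pi)=0$. For $\bu\in V'$, the form $T(\bu,\cdot,\cdot)$ therefore descends to a symmetric bilinear form on $\Pi/V_0$. The vectors $\bu$ for which this form is zero make up a subspace $V$ of codimension
$$
r\leq15h+\tfrac12(h-1)(h-2)
$$
in $\Q^n$, and $(\cF',V)$ is a $2$-pair.

If $V$ contains no $2$-chain, Lemma \ref{descend} gives a $1$-pair of codimension at most $2r+17$. If this contains no $1$-chain, a second application gives
$$
\ord(C)\leq4r+38\leq2h^2+54h+42,
$$
which is false. Hence $C$ takes the shape in (II), with $k=2$ or $k=1$.

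It remains to check the assertions about $c$. If $h\geq3$, then $c\neq0$ when $k=2$, and $c$ is irreducible when $k=1$. If $h=2$, then $\Pi=V_0$, so that $c=0$ when $k=2$. When $k=1$ the non-zero form $c$ vanishes on $V_0$, and so has a linear factor. Since $b=2$, it has exactly two factors. This proves Proposition \ref{normal}.

\section{Estimating $S(\alpha;\ba)$}\label{s:S}

Here $V$ is an isotropic subspace with a $k$-chain. For $\theta\in\R$ and $\bA\in\Z^k$ we put
$$
R(\theta)=\min_{q\geq1}\big(q+B^2\|q\theta\|\big),\qquad
\Phi(\alpha;\bA)=\prod_{i=1}^kR(\alpha A_i)^{-5/2}.
$$
Dirichlet's theorem gives $1\leq R(\theta)\leq2B$ for $B\geq1$.

\begin{lemma}\label{line}
Uniformly in $\theta,\beta\in\R$, we have
$$
\sum_{|j|\ll B}(1+B\|j\theta+\beta\|)^{-2}\ll\frac B{R(\theta)}.
$$
\end{lemma}

\begin{proof}
The points $(j/B,B(j\theta-l))$, with $j,l\in\Z$, form a lattice of determinant $1$. The minimising $q$ gives a primitive vector in it of length $\asymp R(\theta)/B\ll1$. The lattice therefore lies on parallel lines at distance $\gg1$ from each other, with spacing $\gg R(\theta)/B$ along each line. So any unit square contains $O(B/R(\theta))$ lattice points. We now sum over unit squares covering a vertical strip of bounded width.
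\end{proof}

For rational $\theta$ let $\den(\theta)$ denote its denominator.

\begin{lemma}\label{weyl}
Uniformly in $\ba\in\Z^n$ and $\alpha\in\R$, we have
\begin{equation}\label{w1}
S(\alpha;\ba)\ll B^m\sum_{t=1}^5\Phi(\alpha;\bA_t(\ba)).
\end{equation}
For rational $\alpha$, the mean value of $e(\alpha C(\bv))$ over $\bv\in\ba+\Lambda$ is
\begin{equation}\label{w2}
\ll\sum_{t=1}^5\prod_{i=1}^k\den(\alpha A_{t,i}(\ba))^{-5/2}.
\end{equation}
For $\ba\in\R^n$ and $\beta\in\R$, we have
\begin{equation}\label{w3}
\int_{V\otimes\R}w(\ba+\x)e(\beta C(\ba+\x))\dd\x\ll\sum_{t=1}^5\prod_{i=1}^k(1+|\beta A_{t,i}(\ba)|)^{-5/2}.
\end{equation}
\end{lemma}

\begin{proof}
Weyl differencing and \eqref{taylor} give
$$
|S(\alpha;\ba)|^2\leq\sum_{\substack{\bu\in\Lambda\\|\bu|\ll B}}\Big|\sum_{\x\in\Lambda}w\Big(\frac{\ba+\x+\bu}B\Big)w\Big(\frac{\ba+\x}B\Big)e(\alpha T(\bu,\x,\ba))\Big|.
$$
Summing by parts $10k$ times in the direction $\bu_i'$, we see that the inner sum is $O(B^m(1+B\|\alpha T(\bu,\bu_i',\ba)\|)^{-10k})$. We take the geometric mean over $i$, to obtain
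$$
|S(\alpha;\ba)|^2\ll B^m\sum_{\substack{\bu\in\Lambda\\|\bu|\ll B}}\prod_{i=1}^{5k}\big(1+B\|\alpha T(\bu,\bu_i',\ba)\|\big)^{-2}.
$$
Write $\bu=\bu_0+\sum_ij_i\bu_i$, where $|j_i|\ll B$ and $\bu_0$ runs over $O(B^{m-5k})$ vectors. By \eqref{tri}, the $i$th factor does not involve $j_{i+1},\ldots,j_{5k}$, and the coefficient of $j_i$ in it is $\alpha\ell_i(\ba)$. Applying Lemma \ref{line} to $j_{5k},\ldots,j_1$ in turn, we find that
$$
S(\alpha;\ba)\ll B^m\prod_{i=1}^{5k}R(\alpha\ell_i(\ba))^{-1/2}.
$$
Now \eqref{w1} follows from the inequality of the arithmetic and geometric means.

The other two bounds are proved in the same way. In \eqref{w2}, the squared modulus of the mean is at most the proportion of $\bu\in\Lambda$ with $\alpha T(\bu,\bu_i',\ba)\in\Z$ for all $i$. By \eqref{tri} this is at most $\prod_i\den(\alpha\ell_i(\ba))^{-1}$. In \eqref{w3} we integrate by parts, and replace Lemma \ref{line} by the bound
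$$
\int_{|j|\ll1}(1+|j\theta+\theta'|)^{-2}\dd j\ll(1+|\theta|)^{-1}.\qedhere
$$
\end{proof}

The next estimate is what allows the coefficients of a fibre to be as large as $B$. Recall that $\fm$ depends on $M$ and $\Delta$.

\begin{lemma}\label{minor}
Let $\bA\in\Z^k$ with $0<|\bA|\ll B$, and let $g=\gcd(\bA)$. Then
$$
\int_0^1\Phi(\alpha;\bA)\dd\alpha\ll\frac g{|\bA|B^2}.
$$
If $gq\mid M$ for every $q\leq P$, and if $\Delta\leq|\bA|B^2/P$, then
$$
\int_\fm\Phi(\alpha;\bA)\dd\alpha\ll\big(P^{-1/2}+B^{-1/4}\big)\frac g{|\bA|B^2}.
$$
\end{lemma}

\begin{proof}
Put $\theta=g\alpha$. If $\alpha\in\fm$, then $\theta$ lies at distance more than $g/\Delta$ from every fraction with denominator at most $P$. Replacing $\bA$ by $\bA/g$, we may therefore assume that $g=1$. For the second bound we may restrict to those $\theta$ with
\begin{equation}\label{far}
|\theta-a/r|>P/(|\bA|B^2)\quad\text{whenever $r\leq P$.}
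\end{equation}
Components $A_i=0$ contribute a factor $1$, and we discard them. Choose integers $q_i\geq1$ and $a_i$ with $R(\theta A_i)=q_i+B^2|q_iA_i\theta-a_i|$, and let $R_0=\frac12B|\bA|^{-1/2}$.

Suppose first that there is only one component, or that $R(\theta A_i)\leq R_0$ for all $i$. In the latter case
$$
|a_iq_jA_j-a_jq_iA_i|\leq2R_0^2|\bA|B^{-2}<1.
$$
In either case the fractions $a_i/(q_iA_i)$ have a common value $a/r$, in lowest terms. Since $r\mid q_iA_i$ for all $i$ and $g=1$, we have $r\mid\prod_iq_i$. Moreover $R(\theta A_i)=q_i(1+B^2|A_i||\theta-a/r|)$, whence
$$
\Phi(\theta;\bA)\leq r^{-5/2}\big(1+|\bA|B^2|\theta-a/r|\big)^{-5/2}.
$$
Integrating, and summing over $a/r$, we get a contribution $O(|\bA|^{-1}B^{-2})$. Under \eqref{far} we save a further factor $P^{-1/2}$. In particular, the case of one component shows that $\int_0^1R(\theta)^{-5/2}\dd\theta\ll B^{-2}$.

For the remaining $\theta$ there are at least two components, and $R(\theta A_i)>R_0$ for one of them. We bound that factor pointwise and integrate another. This gives a contribution
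$$
\ll R_0^{-5/2}B^{-2}\ll|\bA|^{5/4}B^{-9/2}\ll B^{-1/4}|\bA|^{-1}B^{-2},
$$
which completes the proof.
\end{proof}

\section{Estimating $\varrho(d;\br)$}\label{s:rho}

In this section we are in case (II). We regard $c$ as a form in the $N=n-k$ variables $\bv'=(\x,\z)$. For $d\geq1$ and $\br\in\Z^N$ we put
$$
\varrho(d;\br)=d^{-N}\sum_{\substack{\bv'\bmod d\\d\mid c(\bv')}}e(\br\cdot\bv'/d),\qquad\varrho(d)=\varrho(d;\0).
$$
Since $c$ is homogeneous, $\varrho(d;\br)$ is multiplicative in $d$. Clearly $|\varrho(d;\br)|\leq\varrho(d)\leq1$, and $\varrho(d)=1$ if $c=0$.

\begin{lemma}\label{third}
If $c\neq0$, then $\varrho(p^f)\ll p^{-f/3}$ uniformly in $p$ and $f$, and hence $\varrho(d)\ll d^{-1/4}$. Moreover, the part of a fixed bounded region on which $|c|\leq\lambda$ has volume $O(\lambda^{1/3})$.
\end{lemma}

\begin{proof}
After a unimodular substitution, $c$ contains the cube of some variable with a non-zero coefficient. Fix the other variables and factorise the resulting cubic polynomial. If $|c|\leq\lambda$, for a real or $p$-adic absolute value, then the remaining variable lies within $O(\lambda^{1/3})$ of one of the three roots.
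\end{proof}

For the rest of the section we assume that $k=1$. Write $c$ as a constant multiple of $\prod_jc_j^{m_j}$, with $c_j$ distinct and irreducible over $\Q$. Then
$$
\sum_jm_j=b,\qquad\gamma^{-1}=(b-1)!\prod_jm_j!.
$$
Let $F_j$ be the field of definition of a geometric component of $c_j=0$, and let $\nu_j(p)$ be the number of primes of degree one above $p$ in $F_j$.

The singular locus of $\prod_jc_j=0$ has codimension at least two in affine space, so it accounts for a proportion $O(p^{-2})$ of the residues modulo $p$. Away from it, and for large $p$, at most one $c_j$ is divisible by $p$, and the condition $p^f\mid c$ becomes $p^{\lceil f/m_j\rceil}\mid c_j$. Hensel's lemma and the Lang--Weil estimate therefore give
\begin{equation}\label{LW}
\varrho(p^f)=\frac1p\sum_{j:\,m_j\geq f}\nu_j(p)+O(p^{-3/2}),
\end{equation}
uniformly for $f\geq1$.

\begin{lemma}\label{tauber}
For each $P\geq1$ there is a constant $\lambda_P>0$ such that
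$$
\sum_{\substack{d\leq Y\\p\mid d\,\Rightarrow\,p>P}}d\varrho(d)\sim\lambda_PY(\log Y)^{b-1}
$$
as $Y\to\infty$. As $P\to\infty$ we have $\lambda_P\sim\gamma\prod_{p\leq P}(1-1/p)^b$.
\end{lemma}

\begin{proof}
Let $Z_p(\xi)=\sum_{f\geq0}\varrho(p^f)p^{-f\xi}$. We use \eqref{LW} for $f\leq4$ and Lemma \ref{third} for $f\geq5$. For $\Re\xi\geq-1/30$ this gives
\begin{equation}\label{Zp}
Z_p(\xi)=\big(1+O(p^{-4/3})\big)\prod_j\prod_{f=1}^{m_j}\zeta_{F_j,p}(1+f\xi),
\end{equation}
where $\zeta_{F,p}$ is the Euler factor at $p$ of the Dedekind zeta function of $F$. Hence $\prod_{p>P}Z_p(\xi)$ continues holomorphically to $\Re\xi>-1/30$, apart from a pole of order $b$ at $\xi=0$. Delange's Tauberian theorem \cite{Del} gives the asymptotic formula, with
$$
\lambda_P=\frac1{(b-1)!}\lim_{\xi\to0}\xi^b\prod_{p>P}Z_p(\xi).
$$
By Mertens' theorem for number fields,
$$
\lim_{\xi\to0}\xi\prod_{p>P}\zeta_{F,p}(1+f\xi)\sim\frac1f\prod_{p\leq P}\Big(1-\frac1p\Big)
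$$
as $P\to\infty$. The last assertion now follows from \eqref{Zp}.
\end{proof}

Homogeneity also provides cancellation at the non-zero frequencies.

\begin{lemma}\label{twist}
For each fixed $\br\neq\0$ we have $\sum_{d\leq Y}d|\varrho(d;\br)|=o(Y(\log Y)^{b-1})$.
\end{lemma}

\begin{proof}
Implied constants may depend on $\br$ in this proof. Put $\epsilon=1$ if the linear form $\br\cdot\bv'$ divides $c$, and $\epsilon=0$ otherwise. Let $p$ be large. Let $N_0$ be the number of zeros of $c$ in $\F_p^N$, and let $N_1$ be the number of these with $\br\cdot\bv'=0$. Averaging over the dilations of $\bv'$, we find that
$$
\varrho(p;\br)=\frac{pN_1-N_0}{p^N(p-1)}=\frac\epsilon p+O(p^{-2}),
$$
since $N_0\ll p^{N-1}$ and $N_1=\epsilon p^{N-1}+O(p^{N-2})$.

Next let $f\geq2$. The solutions of $p^f\mid c$ with $p\mid\nabla c$ are invariant under translation by $p^{f-1}\Z^N$. They contribute nothing to $\varrho(p^f;\br)$, because $p\nmid\br$. The other solutions have density $O(p^{-f})$, by Hensel's lemma. Hence $\varrho(p^f;\br)\ll p^{-f}$.

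We use Lemma \ref{third} at the finitely many remaining primes. It follows that $\sum_d|\varrho(d;\br)|d^{-\xi}$ is the product of $\zeta(1+\xi)^\epsilon$ and a Dirichlet series that converges absolutely at $\xi=-1/4$. The sum in the lemma is therefore $O(Y^{3/4})$ if $\epsilon=0$, and $O(Y)$ if $\epsilon=1$. In the second case $c$ is reducible, so that $b\geq2$.
\end{proof}

\section{Derivation of Proposition \ref{caseI}}\label{s:I}

Suppose that we are in case (I). The sum $N_w(B)$ runs over the zeros of $C$ in those cosets $\ba+\Lambda$ for which none of the five vectors $\bA_t(\ba)$ vanishes. We apply \eqref{kernel} to each such coset with $M=W$, and estimate the error by \eqref{w1}.

Fix $t$. Among the cosets that meet the support of $w(\bv/B)$, each value $\bA$ of $\bA_t$ is taken $O(B^{n-m-3})$ times, and $|\bA|\ll B$. The second bound in Lemma \ref{minor} applies if $\gcd(\bA)\leq P$ and $|\bA|\geq B/P$. Otherwise we use the first. Now
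$$
\sum_{\substack{\bA\in\Z^3,~0<|\bA|\leq Y\\\gcd(\bA)=g}}\frac g{|\bA|}\ll\frac{Y^2}{g^2}.
$$
The total error is therefore
$$
\ll B^{n-5}\Big(\big(P^{-1/2}+B^{-1/4}\big)B^2+\sum_{g>P}\frac{B^2}{g^2}+\frac{B^2}{P^2}\Big)\ll\big(P^{-1/2}+B^{-1/4}\big)B^{n-3}.
$$

For the main term, note that $w(\bv/B)\Theta_{W,\Delta}(C(\bv))=B^{-3}\chi(\bv)\Psi(\bv/B)$. The omitted cosets contain only $O(B^{n-3})$ points in the support, and may be restored. Splitting into residue classes modulo $W$, we obtain
$$
\limsup_{B\to\infty}\Big|\frac{N_w(B)}{B^{n-3}}-\overline\chi\int\Psi\Big|\ll P^{-1/2}.
$$
We let $\eta\to0$, then $E\to\infty$, and finally $P\to\infty$. Proposition \ref{caseI} follows from Lemma \ref{limits}.

\section{Derivation of Proposition \ref{caseII}}\label{s:II}

In case (II) the cosets of $\Lambda$ are indexed by $(\y,\z)$. Put $g=\gcd(\y)$. Since $C(\bv)\equiv c(\z)\bmod g$, a coset contains no zeros unless $g\mid c(\z)$. The forms $\ell_i$ involve $\y$ only. If $D$ is the product of the absolute values of the determinants of $\bA_1,\ldots,\bA_5$, then
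\begin{equation}\label{At}
g\mid\gcd(\bA_t(\y)),\qquad\gcd(\bA_t(\y))\mid Dg,\qquad|\bA_t(\y)|\asymp|\y|.
\end{equation}
Lemmas \ref{weyl} and \ref{minor} therefore give
\begin{equation}\label{fibre}
\int_0^1|S(\alpha;\ba)|\dd\alpha\ll B^{m-2}g/|\y|
\end{equation}
for $0<|\y|\ll B$. This also bounds the weighted number of zeros in the coset. For given $\y$ there are $O(\varrho(g)B^s)$ vectors $\z$ with $|\z|\ll B$ and $g\mid c(\z)$.

We begin by removing small $\y$. Let $0<\delta<1$. If $k=2$, the zeros with $0<|\y|\leq2\delta B$ contribute
$$
\ll B^{n-4}\sum_{0<|\y|\leq2\delta B}\frac{g\varrho(g)}{|\y|}\ll\delta B^{n-3}\sum_{g\leq2B}\frac{\varrho(g)}g\ll\delta B^{n-3}\cL,
$$
where we have used Lemma \ref{third} when $c\neq0$.

If $k=1$, then $g=|y|$, and a zero also satisfies $c(\z)\ll gB^2$. Cover the region $|\z|\ll B$ by disjoint cubes of side $g$. Since $c$ varies by $O(gB^2)$ on each cube, Lemma \ref{third} shows that the relevant cubes have total volume $O(B^s(g/B)^{1/3})$. Thus the contribution is
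$$
\ll B^{n-3}\sum_{g\leq2\delta B}\varrho(g)(g/B)^{1/3}\ll\delta^{1/3}B^{n-3}\cL,
$$
by Lemma \ref{tauber} and partial summation.

In both cases $N_w(B)-N_{w_\delta}(B)\ll\delta^{1/3}B^{n-3}\cL$. By Lemma \ref{limits}, it is enough to prove the proposition for $w_\delta$. So we assume from now on that $w$ vanishes near $\y=\0$. Then $|\y|\asymp B$ throughout, and the sum of \eqref{fibre} over the $\z$ with $g\mid c(\z)$ is $O(B^{n-k-3}g\varrho(g))$.

We claim that
\begin{equation}\label{mass}
\sum_{0<|\y|\ll B}g\varrho(g)\ll B^k\cL,\qquad
\sum_{\substack{0<|\y|\ll B\\p^E\mid g}}g\varrho(g)\ll p^{-E/3}B^k\cL.
\end{equation}
If $k=2$, there are $O(B^2/g^2)$ vectors $\y$ for each $g$, and both bounds follow from $\varrho(p^Eg')\leq\varrho(g')$. If $k=1$, the first bound is in Lemma \ref{tauber}. For the second, the terms with $p^f\,\|\,g$ contribute $O(\varrho(p^f)B\cL)$, and we sum over $f\geq E$ using Lemma \ref{third}.

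Since $2^E\geq P^6$, the zeros with $p^E\mid g$ for some $p\leq P$ contribute $O(P^{-1}B^{n-3}\cL)$. For any other $\y$, let $d(\y)$ be the largest divisor of $g$ that is coprime to $W$. We apply \eqref{kernel} with
$$
M=Wd(\y).
$$
This is a multiple of $g\prod_{p\leq P}p^E$. In particular, the left hand side of \eqref{kernel} is zero unless $g\mid c(\z)$. By \eqref{At}, the hypotheses of the second part of Lemma \ref{minor} hold for each $\bA_t(\y)$ once $P$ is large enough. Summing the errors by means of \eqref{mass}, we conclude that
\begin{equation}\label{approx}
N_w(B)=B^{-3}\Sigma+O\big((P^{-1/2}+B^{-1/4})B^{n-3}\cL\big),
\end{equation}
where
$$
\Sigma=\sum_{\bv\in\Z^n}\Psi(\bv/B)\,\chi(\bv)\,d(\y)\,\one_{d(\y)\mid c(\z)}.
$$

\begin{lemma}\label{Sigma}
We have $\Sigma=(\kappa_P\overline\chi\int\Psi+o(1))B^n\cL$. Here $\kappa_P$ is independent of $E$ and $\eta$, and $\kappa_P\sim\gamma\prod_{p\leq P}(1-1/p)^{b-1}$ as $P\to\infty$.
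\end{lemma}

\begin{proof}
Implied constants may depend on $W$ and $\eta$ in this proof. The variables $d$ and $l$ run over positive integers coprime to $W$.

Suppose first that $k=2$. By M\"obius inversion,
$$
\Sigma=\sum_{dl\ll B}\mu(l)\,d\sum_{\substack{\bv\in\Z^n\\dl\mid\y,~d\mid c(\z)}}\Psi(\bv/B)\chi(\bv).
$$
We split $\x,\y,\z$ into residue classes modulo $W$, $dlW$ and $dW$, respectively. By the Chinese remainder theorem, the inner sum is
$$
B^n\frac{\varrho(d)}{(dl)^2}\Big(\overline\chi\int\Psi+O\Big(\frac{dl}B\Big)\Big).
$$
Completing the sum over $l$, we obtain
$$
\frac\Sigma{B^n}=\overline\chi\int\Psi\cdot\prod_{p>P}\Big(1-\frac1{p^2}\Big)\sum_{d\ll B}\frac{\varrho(d)}d+O\Big(\frac1B\sum_{dl\ll B}\frac{\varrho(d)}l\Big).
$$
If $c\neq0$, Lemma \ref{third} shows that the error term is $o(1)$, and that the series over $d$ converges to a value that tends to $1$ as $P\to\infty$. If $c=0$, the error term is $O(1)$, and the sum over $d$ is asymptotic to $\prod_{p\leq P}(1-1/p)\log B$. This proves the lemma for $k=2$.

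Now let $k=1$. We write $y=\pm g_1d$, where $g_1$ runs over the divisors of $\prod_{p\leq P}p^{E-1}$ and $d\ll B$. For fixed $y$ we apply Poisson summation modulo $Wd$ to $\bv'=(\x,\z)$. Let $\widehat\Psi_y$ be the Fourier transform of $\Psi$ in these $n-1$ variables, with the remaining argument set equal to $y/B$. The frequency $\br$ contributes
$$
B^{n-1}d\,\widehat\Psi_y\Big(\frac{B\br}{Wd}\Big)
$$
times the mean value of $\chi(\bv)\one_{d\mid c(\bv')}e(\br\cdot\bv'/(Wd))$. By the Chinese remainder theorem, this mean has modulus at most $W|\varrho(d;\br)|$. Since $d\ll B$, the non-zero frequencies contribute
$$
\ll B^{n-1}\sum_{\br\neq\0}|\br|^{-n}\sum_{d\ll B}d|\varrho(d;\br)|.
$$
The inner sum is $O(B\cL)$ uniformly in $\br$, by Lemma \ref{tauber}. It is $o(B\cL)$ for each $\br$, by Lemma \ref{twist}. Hence the total is $o(B^n\cL)$, by dominated convergence.

For $\br=\0$ the mean value is $\chi_1(y)\varrho(d)$, where $\chi_1(y)$ is the mean of $\chi$ over $\bv'$. As $\chi$ is invariant under multiplication by units modulo $W$, we have $\chi_1(\pm g_1d)=\chi_1(g_1)$. Lemma \ref{tauber} and partial summation now give
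$$
\Sigma=\Big(\lambda_P\int\Psi\cdot\sum_{g_1}\frac{\chi_1(g_1)}{g_1}+o(1)\Big)B^n\cL.
$$
The integers of the form $\pm g_1d$ have density $g_1^{-1}\prod_{p\leq P}(1-1/p)$, so that
$$
\overline\chi=\prod_{p\leq P}\Big(1-\frac1p\Big)\sum_{g_1}\frac{\chi_1(g_1)}{g_1}.
$$
The lemma follows, with $\kappa_P=\lambda_P\prod_{p\leq P}(1-1/p)^{-1}$.
\end{proof}

Inserting Lemma \ref{Sigma} into \eqref{approx}, we have
$$
\limsup_{B\to\infty}\Big|\frac{N_w(B)}{B^{n-3}\cL}-\kappa_P\overline\chi\int\Psi\Big|\ll P^{-1/2},
$$
with an implied constant that is independent of $P,E$ and $\eta$. We let $\eta\to0$ and $E\to\infty$, using Lemma \ref{limits}, and then let $P\to\infty$. Since $\kappa_P\prod_{p\leq P}\sigma_p\to\gamma\fS$, this establishes Proposition \ref{caseII}.

\section{The local densities}\label{s:local}

We now prove Proposition \ref{local} and Lemma \ref{limits}. Since $\ell_1\neq0$, polarisation gives a vector $\bv\in V$ with $T(\bv,\bv,\cdot)\neq0$. This is a non-singular rational zero of $C$, and it may be scaled to lie close to $\0$. By Hensel's lemma and the implicit function theorem, $\sigma_p$ is positive as soon as it exists, and so is $\sigma_\infty(w)$ if $w(\0)>0$.

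Put $I(\beta)=\int w(\bv)e(\beta C(\bv))\dd\bv$. If $I$ is integrable, then the push-forward of $w(\bv)\dd\bv$ under $C$ has a continuous density. In that event $\sigma_\infty(w)$ exists, and
\begin{equation}\label{real}
\int\Psi=\int\widehat K(\eta\beta)I(\beta)\dd\beta\longrightarrow\int I(\beta)\dd\beta=\sigma_\infty(w)
\end{equation}
as $\eta\to0$.

In case (I), integrating \eqref{w3} over $\ba$ gives $I(\beta)\ll(1+|\beta|)^{-3}$, so that \eqref{real} holds. Next let $\gcd(a,q)=1$. The mean of $\den(aA/q)^{-5/2}$ over $A\bmod q$ is
$$
q^{-1}\sum_{r\mid q}\varphi(r)r^{-5/2}\ll q^{-1}.
$$
The image of $\bA_t$ has finite index in $\Z^3$. Averaging \eqref{w2} over $\ba$ therefore shows that the mean of $e(aC(\bv)/q)$ is $O(q^{-3})$. It follows that $\sigma_p$ exists and equals $1+O(p^{-2})$. This settles case (I).

In case (II) we work fibre by fibre, beginning with a prime $p$. For $(\y,\z)\in\Z_p^{k+s}$, let $G_f(\y,\z)$ be $p^f$ times the measure of the set of $\x\in\Z_p^m$ with $p^f\mid C(\bv)$. Suppose that $\y\neq\0$, and let $p^j$ be the largest power of $p$ that divides $\y$. If $f\leq j$, then $G_f=p^f\one_{p^f\mid c(\z)}$. If $f>j$, then $G_f=0$ unless $p^j\mid c(\z)$.

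Suppose that $f>j$ and $p^j\mid c(\z)$, and detect the congruence with additive characters. The characters of order at most $p^j$ contribute $p^j$ in total. By \eqref{w2} and \eqref{At}, each character of order $p^i>p^j$ contributes $O(p^{-5(i-j)/2})$. Hence $G_f\ll p^j$, and $G_f$ converges to a limit $p^j(1+O(p^{-3/2}))$ as $f\to\infty$.

In all cases, then,
$$
G_f(\y,\z)\ll\sum_{i\geq0}p^i\,\one_{p^i\mid\y}\,\one_{p^i\mid c(\z)}.
$$
The right hand side has integral $\sum_ip^{(1-k)i}\varrho(p^i)$, which is finite by Lemma \ref{third} and the fact that $c\neq0$ when $k=1$. By dominated convergence, $\sigma_p$ exists and
$$
\sigma_p=\big(1+O(p^{-3/2})\big)(1-p^{-k})\sum_{j\geq0}p^{(1-k)j}\varrho(p^j).
$$
Dominated convergence also shows that the integral of $G_{2E}$ over $p^E\nmid\y$ tends to $\sigma_p$. This is the first assertion of Lemma \ref{limits}.

If $k=2$, we deduce that $(1-1/p)^{b-1}\sigma_p=1+O(p^{-4/3})$. If $k=1$, then \eqref{Zp} gives
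$$
\Big(1-\frac1p\Big)^{b-1}\sigma_p=1+\sum_j\frac{m_j(\nu_j(p)-1)}p+O(p^{-4/3}),
$$
and each series $\sum_p(\nu_j(p)-1)/p$ converges by the prime ideal theorem. In either case $\fS$ exists and is positive.

It remains to treat the real place. By \eqref{w3} and \eqref{At},
$$
\int w(\bv)e(\beta C(\bv))\dd\x\ll(1+|\beta||\y|)^{-5/2}.
$$
Thus \eqref{real} holds if $w$ vanishes near $\y=\0$. For a general weight, the same bound shows that the push-forward of $w\dd\x$ has density $O(|\y|^{-1})$. Hence
$$
\frac1\eta\int_{|C(\bv)|\leq\eta}w(\bv)\dd\x\ll\frac1{|\y|+\eta},
$$
and the left hand side vanishes unless $c(\z)\ll|\y|+\eta$. After integration over $\z$ we get $O(|\y|^{-1})$ if $k=2$, and $O(|\y|^{-2/3})$ if $k=1$, by Lemma \ref{third}. The region $|\y|\leq2\delta$ therefore contributes $O(\delta^{1/3})$, uniformly in $\eta$. It follows that $\sigma_\infty(w)$ exists and equals $\sigma_\infty(w_\delta)+O(\delta^{1/3})$. Proposition \ref{local} and Lemma \ref{limits} are now proved.

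\section{The exponents in Manin's conjecture}\label{s:geom}

Finally we prove Proposition \ref{geom}, by reading the geometry off from the local densities. An irreducible cubic form that factors over $\overline\Q$ has order at most $3$, so $X$ is geometrically integral. Let $\pi:Y\to X$ be a resolution over $\Q$ that is an isomorphism above the smooth locus $X^\circ$. We may suppose that the complement of $X^\circ$ in $Y$ is a normal crossings divisor, with irreducible components $\cD_i$ over $\Q$. If $H$ is the hyperplane class, adjunction gives
$$
K_Y+(n-3)\pi^*H\sim\sum_ia_i\cD_i,
$$
where the integers $a_i$ are the discrepancies.

Let $\sigma_p^\circ$ be the volume of the set of non-singular zeros of $C$ in $\Z_p^n$, for the Gelfand--Leray form. Hensel's lemma gives $\sigma_p^\circ\leq\sigma_p$. The Tamagawa volume of $X^\circ(\Q_p)$ is
$$
\tau_p=(1-p^{-1})^{-1}(1-p^{3-n})\sigma_p^\circ,
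$$
which is therefore finite. On $Y(\Q_p)$ the Tamagawa measure has density comparable to $\prod_i|t_i|_p^{a_i}$, where $t_i$ is a local equation for $\cD_i$. If some $a_i\leq-1$, this has infinite integral for any large $p$ at which a geometric component of $\cD_i$ is defined over $\F_p$. Hence $a_i\geq0$ for all $i$, so that $X$ is normal and has canonical singularities.

The divisor $\sum_ia_i\cD_i$ is now effective and exceptional. The predicted order of growth is therefore $B^{n-3}(\log B)^{b'-1}$, where
$$
b'=\rank\Pic(Y)-\#\{i:~a_i>0\};
$$
see \cite{BT}. We must show that $b'=b$.

Blowing up the vertex of the affine cone over $X$ gives a line bundle over $X$, and the exceptional divisor has discrepancy $n-4\geq0$. So the cone is also canonical. Both $X$ and the cone have rational singularities, by \cite[Theorem 5.22]{KM}. We now use a theorem of Aizenbud and Avni \cite[\S3]{AA}. It applies to a flat morphism of smooth varieties over $\Q_p$ whose fibres are reduced with rational singularities. It states that the push-forward of a smooth, compactly supported measure has a continuous density, given at each point by the Gelfand--Leray integral over the smooth part of the fibre. Applied to $C:\mathbb{A}^n\to\mathbb{A}^1$, whose non-zero fibres are smooth, this gives $\sigma_p^\circ=\sigma_p$. Consequently
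\begin{equation}\label{prod}
\prod_{p\leq P}(1-1/p)^b\tau_p\longrightarrow\fS/\zeta(n-3)>0.
\end{equation}

On the other hand, let $d=n-2=\dim Y$ and let $p$ be large. The residue disc of a point of $Y(\F_p)$ has Tamagawa volume $p^{-d}$ if the point lies on no $\cD_i$ with $a_i>0$, and volume $O(p^{-d-1})$ otherwise. Hence
$$
\tau_p=p^{-d}\Big(\#Y(\F_p)-\sum_{a_i>0}\#\cD_i(\F_p)\Big)+O(p^{-2}).
$$
Since $X$ is a cubic hypersurface with rational singularities, $H^j(Y,\mathcal{O}_Y)=0$ for $j=1,2$. The Weil conjectures then give
$$
p^{-d}\#Y(\F_p)=1+p^{-1}\operatorname{tr}\big(\mathrm{Frob}_p\mid\Pic(Y_{\overline\Q})\otimes\Q\big)+O(p^{-3/2}).
$$
By the Lang--Weil estimate, $p^{1-d}\#\cD_i(\F_p)$ is within $O(p^{-1/2})$ of the number of geometric components of $\cD_i$ fixed by $\mathrm{Frob}_p$. The Chebotarev density theorem now shows that
$$
\sum_{p\leq P}\log\tau_p=b'\log\log P+O(1).
$$
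Comparing this with \eqref{prod}, we conclude that $b'=b$.

\end{document}
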